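\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Stab}{Stab}
\numberwithin{equation}{section}

\title{A Short Proof of Exponential Genericity of WPD Elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated group, not virtually cyclic, that acts on a geodesic metric space with a strongly contracting WPD element. We give a short, self-contained proof of the theorem of Ding and Yang that such elements are exponentially generic in every word metric on $G$. The proof uses no projection complex. It rests on a count of the edges of a forest and on a linear bound for a Poincar\'e series at the critical exponent. The latter also shows that finitely generated acylindrically hyperbolic groups have purely exponential growth for every finite generating set.
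\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Mapping class groups, $\mathrm{Out}(F_r)$ and other acylindrically hyperbolic groups \cite{Osin} are usually studied through non-proper actions in which some elements are strongly contracting and satisfy the WPD condition of Bestvina--Fujiwara \cite{BF}. This paper concerns the proportion of such elements in a ball of a Cayley graph.

Let $S$ be a finite symmetric generating set of a group $G$. Write $d_S$ for the word metric, $\|g\|=d_S(1,g)$, and $B_n$ and $S_n$ for the ball and the sphere of radius $n$ about $1$. By Fekete's lemma, the growth rate
\[
\omega=\lim_{n\to\infty}\frac{\log|B_n|}{n}
\]
exists, and $|B_n|\ge e^{\omega n}$ for all $n$. Our purpose is to give an elementary proof of the following theorem of Ding and Yang \cite[Theorem~A]{DY}.

\begin{mainthm}[Exponential genericity of WPD elements]\label{ThmGeneric}
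Suppose that a finitely generated group $G$, not virtually cyclic, acts by isometries on a geodesic metric space $X$ with a strongly contracting WPD element. For each finite symmetric generating set $S$ there are $c>0$ and $0<\lambda<1$ such that, for all $n\ge1$,
\[
\frac{|\{g\in B_n: g\text{ is a strongly contracting WPD element on }X\}|}{|B_n|}\ge 1-c\lambda^n.
\]
\end{mainthm}

The hypothesis in \cite{DY} is that there are two independent strongly contracting WPD elements. It implies ours, because any two infinite order elements of a virtually cyclic group have a common nontrivial power.

\medskip
\noindent\textbf{Applications to mapping class groups and $\mathrm{Out}(F_r)$.}
As explained in \cite{DY}, the theorem applies to the curve complex \cite{MM,BF} and to the free factor complex \cite{BFe}. It shows that pseudo-Anosov elements and fully irreducible elements are exponentially generic. Our proof also recovers the linear lower bound on their translation lengths (Remark~\ref{rem:translation}). We do not reprove the results of \cite{DY} on almost maximal stable length, growth tightness or conjugacy classes.

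\subsection{Applications to growth and conjugacy}
One step of the proof is a statement which, to our knowledge, is new.

\begin{mainthm}[Purely exponential growth]\label{ThmGrowth}
For $G$ and $S$ as in Theorem~\ref{ThmGeneric}, there is $M\ge1$ such that
\[
e^{\omega n}\le |B_n|\le Me^{\omega n}\qquad\text{for all }n\ge0.
\]
In particular, this holds for every finitely generated acylindrically hyperbolic group.
\end{mainthm}

This answers Choi's question \cite[Question~1.7]{ChoiAH} on mapping class groups and $\mathrm{Out}(F_r)$. Yang \cite{YangSCC} proved it when the Cayley graph itself has a strongly contracting element. In general, Ding and Yang obtained the upper bound $e^{\omega n+o(n)}$, with a polynomial error factor for mapping class groups \cite{DYtrack}. Theorem~\ref{ThmGrowth} also verifies the growth hypothesis under which \cite{DY} proves that the conjugacy growth series is transcendental.

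\subsection{The main geometric mechanism}
Fix a long finite segment $\gamma$ of one contracting WPD axis. An element $x\in G$ is a \emph{barrier} for two points of $X$ if their projections to $x\gamma$ are far apart. The difficulty is that the image in $X$ of a word geodesic may cross a barrier and later cross back.

We look at a path of length $n$ only once every $L$ steps. In a tree, the convex hull of $N$ points has fewer than $N$ branch points. The analogous statement for barriers, Lemma~\ref{lem:branch}, shows that on all but $O(n/L)$ barriers the sampled points project to just two clusters. Such a barrier $x$ can be crossed only by a jump between consecutive samples, and the WPD condition forces each jump to occur near $x$ in the word metric. A word geodesic is near $x$ only during a bounded interval of time, so it cannot undo the crossing later.

\subsection{Previous work and comparison}
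Genericity in word-metric balls was proved by Gekhtman--Taylor--Tiozzo \cite{GTT} for hyperbolic groups, and by Yang \cite{YangGen} for Cayley graphs with a strongly contracting element. For mapping class groups, Choi obtained an exponential rate for special generating sets \cite{ChoiExp} and a superpolynomial rate for all of them \cite{ChoiPA}. He then proved genericity, without a rate, for acylindrically hyperbolic groups \cite{ChoiAH}.

The closest work is \cite{DY}. Its proof uses projection complexes \cite{BBF,BBFS}, admissible paths and divergence of WPD elements. It proceeds through an anchored length estimate proved by induction, insertions at linearly many places of a word, and guard decompositions. We use none of these tools, but we owe three ideas to that paper: a word geodesic can backtrack over only a small density of axes; the multiplicity of an insertion is bounded by the number of axes crossed; and elements with a short expression as a conjugate can be discarded. Here the first idea is implemented by the forest count, and the second requires only one insertion.

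The material in Section~\ref{SecPrelim} and Lemma~\ref{lem:criterion} consists of variants of standard facts, which we prove for completeness. The word ``barrier'' and the use of bounded connecting elements come from \cite{YangSCC}. The localization of crossings in the word metric goes back to Sisto \cite{Sisto} and is central to \cite{ChoiAH}. Our truncated projections resemble the curtains of \cite{PSZ}. The proof of Proposition~\ref{prop:series} is related to McMillan's proof of Kraft's inequality \cite{McM}, to Sullivan's shadow lemma (see \cite{Coulon}), and to the separator arguments of Fujiwara--Sela \cite{FS} and Fujiwara \cite{Fuj}.

\subsection{Proof strategy}
Let $\ell(h)$ be the number of barriers between a base point $o$ and $ho$. Cut the middle third of a geodesic word for $g$ into blocks of a large fixed length $T$.

\medskip
\noindent\textbf{(1).} Suppose that half of the blocks have more than $\varepsilon T$ barriers, and that the middle third stays away from the adjacent copies of $g$ in the periodic path labeled by $\cdots ggg\cdots$. Then some barrier separates $\{g^{-1}o,o\}$ from $\{go,g^2o\}$ (Proposition~\ref{prop:gates}).

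\medskip
\noindent\textbf{(2).} The sum of $e^{-\omega\|h\|}$ over all $h$ with $\ell(h)\le r$ grows at most linearly in $r$ (Proposition~\ref{prop:series}). This gives Theorem~\ref{ThmGrowth}. It also gives one $\varepsilon>0$ for which, at arbitrarily large scales $T$, few blocks have at most $\varepsilon T$ barriers.

\medskip
\noindent\textbf{(3).} A barrier as in (1) makes $g$ strongly contracting and WPD. By (2), the hypotheses of (1) fail only for an exponentially small proportion of elements.

\medskip
\noindent\textbf{Organization.}
Section~\ref{SecPrelim} sets up barriers, and Sections~\ref{SecGates}, \ref{SecCount} and~\ref{SecGeneric} carry out the three steps. The only outside results used in the proofs are Fekete's lemma and the amenability of groups of subexponential growth.

\section{Preliminaries}\label{SecPrelim}

\subsection{Strongly contracting elements}
Let $G$ act by isometries on a geodesic metric space $(X,d)$. For $Y\subseteq X$, let $\pi_Y(y)$ be the set of points of $Y$ nearest to $y$.

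\begin{defn}
An element $g\in G$ is \emph{strongly contracting} if, for some $o\in X$ and $C_0>0$, the map $i\mapsto g^io$ is a quasi-isometric embedding of $\mathbb Z$ whose image $Y$ satisfies
\[
d(y,z)\le d(y,Y)\quad\Longrightarrow\quad\diam\bigl(\pi_Y(y)\cup\pi_Y(z)\bigr)\le C_0 .
\]
It is \emph{WPD} if for all $r>0$ and $y\in X$ there is $N\in\mathbb N$ for which the set
\[
\Stab_r(y,g^Ny)=\{h\in G: d(y,hy)\le r,\ d(g^Ny,hg^Ny)\le r\}
\]
is finite.
\end{defn}

From now on $G$, $S$ and $X$ are as in Theorem~\ref{ThmGeneric}. Fix a strongly contracting WPD element $f$, with $o$ and $C_0$ as in the definition. Put $o_i=f^io$ and $A=\{o_i:i\in\mathbb Z\}$. Bounded subsets of $A$ are finite, so nearest points exist. No nontrivial power of $f$ fixes a point, so we can choose a coordinate $q:X\to\mathbb Z$ with
\[
o_{q(y)}\in\pi_A(y),\qquad q(fy)=q(y)+1 .
\]

\begin{lem}\label{lem:axis}
There is $C\ge1$ such that the following hold for all $y,z\in X$.
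\begin{enumerate}
\item If $d(y,z)\le d(y,A)$, then $|q(y)-q(z)|\le C$.
\item If $|q(y)-q(z)|>C$, then every geodesic $[y,z]$ passes within $C$ of $o_i$ for each $i$ between $q(y)$ and $q(z)$, inclusive.
\end{enumerate}
\end{lem}

\begin{proof}
We bound $\Delta=d(o_{q(y)},o_{q(z)})$ in three situations. If $d(y,z)\le d(y,A)$, then $\Delta\le C_0$. If $d(y,z)\le1$, then either the first case applies, or $d(y,A)<1$ and $\Delta\le4$. Finally, suppose that $[y,z]$ stays at distance at least $2C_0$ from $A$. Its length is at most $d(y,A)+\Delta+d(z,A)$. So it splits into an initial piece of length at most $d(y,A)$, a final piece of length at most $d(z,A)$, and at most $\Delta/(2C_0)+1$ pieces of length at most $2C_0$. Contraction applies to each piece, so $\Delta\le3C_0+\Delta/2$, that is, $\Delta\le6C_0$. Hence there is $C_1$ with $|q(y)-q(z)|\le C_1$ in all three situations. This gives (1).

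For (2), assume $|q(y)-q(z)|>2C_1$ and subdivide $[y,z]$ into steps of length at most $1$. Some subdivision point $v$ has $|q(v)-i|\le C_1$. One of $q(y),q(z)$ differs from $q(v)$ by more than $C_1$. Moving from $v$ towards that endpoint, let $v'$ be the first subdivision point with $|q(v')-q(v)|>C_1$. By the third case, $[v,v']$ contains a point $w$ with $d(w,A)<2C_0$. By the second case and the choice of $v'$, we have $|q(w)-i|\le3C_1$. Thus $d(w,o_i)\le2C_0+3C_1d(o,fo)$.
\end{proof}

\subsection{WPD elements}
The next lemma is the only place where we use that $G$ is not virtually cyclic. Its proof adapts the usual argument for the elementary closure of $f$; compare \cite[Proposition~6]{BF}.

\begin{lem}\label{lem:cover}
There are $u\in G$ and $\beta\in\mathbb N$ such that $H=\{h\in G:|q(ho)|\le\beta\}$ satisfies $G=H\cup uH$. Moreover, $\omega>0$.
\end{lem}

\begin{proof}
Let $U$ be the set of $u\in G$ for which $q(uA)$ is unbounded. By Lemma~\ref{lem:axis}(2), a geodesic with endpoints in $A$ is covered by subsegments of bounded length with endpoints near $A$. So it lies in a uniform neighborhood of $A$. Now apply Lemma~\ref{lem:axis}(2) to geodesics with endpoints in $uA$. We obtain $C'$, independent of $u\in U$, such that $d(o_j,uA)\le C'$ for all $j$ in arbitrarily long intervals.

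Choose $N$ with $\Stab_{2C'}(o,o_N)$ finite. Then
\[
V=\{v\in G: d(vo,o)\le C',\ d(vo_N,A)\le C'\}
\]
is finite. Indeed, $vo_N$ is $C'$-close to one of finitely many points of $A$, and if this point is the same for $v$ and $v'$, then $v^{-1}v'\in\Stab_{2C'}(o,o_N)$.

Let $u\in U$. For infinitely many $j$ there is $i$ with $f^{-i}u^{-1}f^j\in V$. In particular, $u\in\langle f\rangle V^{-1}\langle f\rangle$. Two values of $j$ give the same element of $V$, so $f^au=uf^b$ for some $a,b\ne0$. This relation shows that $u^{-1}\in U$ and that $\langle f\rangle u\langle f\rangle$ is a finite union of left cosets of $\langle f\rangle$. Hence $U=U^{-1}$ lies in finitely many left cosets of $\langle f\rangle$, and we can choose $u\in G\setminus U$.

Take $\beta$ with $|q|\le\beta-C$ on $uA\cup u^{-1}A$, and let $h\in G$. If $d(ho,uA)\le d(ho,A)$, then $h\in H$ by Lemma~\ref{lem:axis}(1). Otherwise $d(u^{-1}ho,u^{-1}A)\le d(u^{-1}ho,A)$, and $u^{-1}h\in H$ for the same reason.

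Finally, two translates of $H$ cover $G$, while the translates $f^{(2\beta+1)i}H$, $i\in\mathbb Z$, are pairwise disjoint. So $G$ has no left-invariant mean, and $\omega>0$.
\end{proof}

\subsection{Barriers}
Choose $N$ with $\Stab_{2C+1}(o,o_N)$ finite. Fix an integer $\theta\ge\max\{C,N\}$ such that $d(o_i,o_j)>3C+1$ whenever $|i-j|>\theta$. Put
\[
D=30\theta,\qquad\gamma=\{o_i:|i|\le D\},\qquad p=\max\{-D,\min\{q,D\}\}.
\]
For $x\in G$ and $y,z\in X$, define
\[
p_x(y)=p(x^{-1}y),\qquad d_x(y,z)=|p_x(y)-p_x(z)|.
\]
Each $d_x$ is a pseudometric on $X$, and $d_{hx}(hy,hz)=d_x(y,z)$ for $h\in G$.

\begin{defn}
An element $x\in G$ is a \emph{barrier} for $(y,z)$ if $d_x(y,z)>50\theta$. For $h\in G$, let $\ell(h)$ be the number of barriers for $(o,ho)$.
\end{defn}

\begin{lem}\label{lem:barrier}
There is $c_0>0$ such that the following hold for all $y,z\in X$.
\begin{enumerate}
\item If $d_x(y,z)>\theta$, then every geodesic $[y,z]$ passes within $C$ of $x\gamma$, and $d(y,z)>d(y,x\gamma)+1$.
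\item At most $c_0(d(y,z)+1)$ elements $x\in G$ satisfy $d_x(y,z)>\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $d_x(y,z)>\theta$, and let $i<j$ be the two numbers $p_x(y),p_x(z)$. Both lie between $q(x^{-1}y)$ and $q(x^{-1}z)$. By Lemma~\ref{lem:axis}(2), $[y,z]$ passes within $C$ of each of $xo_i,\dots,xo_j$. The points of $[y,z]$ near $xo_i$ and $xo_j$ are more than $C+1$ apart, and both are at distance at least $d(y,x\gamma)-C$ from $y$. This proves (1).

For (2), fix one geodesic $[y,z]$ and cut it into at most $d(y,z)+1$ pieces of length $1$, the last possibly shorter. Assign to $x$ the integer $i\in[-D,D]$, a piece passing within $C$ of $xo_i$, and a piece passing within $C$ of $xo_{i+N}$. The two pieces are at distance at most $d(o,o_N)+2C$, so the number of possible assignments is at most a constant times $d(y,z)+1$. If $x$ and $x'$ have the same assignment, then $(xf^i)^{-1}x'f^i$ lies in the finite set $\Stab_{2C+1}(o,o_N)$.
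\end{proof}

Say that $x,x'\in G$ are \emph{apart} if the $d_x$-diameter of $x'\gamma$ and the $d_{x'}$-diameter of $x\gamma$ are both at most $\theta$. Let $E$ be the set of elements that are not apart from $1$. Then $1\in E$, and $x,x'$ are apart exactly when $x^{-1}x'\notin E$. If $x\in E$, then $\gamma$ has diameter greater than $\theta$ for $d_x$ or for $d_{x^{-1}}$. Since $\gamma$ is finite, Lemma~\ref{lem:barrier}(2) shows that $E$ is finite.

Define the \emph{shadow} of $x$ by
\[
\Omega(x)=\{z\in X:d_x(o,z)>4\theta\}.
\]
The first assertion below is a form of the Behrstock inequality \cite{Beh}.

\begin{lem}\label{lem:behrstock}
Let $x$ and $x'$ be apart.
\begin{enumerate}
\item Every $y\in X$ satisfies $d_x(y,x'o)\le2\theta$ or $d_{x'}(y,xo)\le2\theta$.
\item If $d(o,x\gamma)\le d(o,x'\gamma)$, then $d_x(z,x'o)\le2\theta$ for all $z\in\Omega(x')$.
\end{enumerate}
\end{lem}

\begin{proof}
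Suppose $d(y,x\gamma)\le d(y,x'\gamma)$, and let $w\in x\gamma$ be nearest to $y$. Lemma~\ref{lem:barrier}(1) gives $d_{x'}(y,w)\le\theta$, so $d_{x'}(y,xo)\le2\theta$. By symmetry, this proves (1). In (2), the same estimate with $y=o$ gives $d_{x'}(z,xo)>2\theta$ for $z\in\Omega(x')$, and we apply (1) to $z$.
\end{proof}

\section{Barriers along word geodesics}\label{SecGates}

\subsection{Setup and the main proposition}
For each $g\in S_n$, fix a word geodesic $1=g_0,g_1,\dots,g_n=g$. Extend it to a path indexed by $\mathbb Z$ by the rule $g_{t+n}=gg_t$. All times below are integers.

Given integers $T\ge1$ and $n\ge3T$, put
\[
k=\lfloor n/(3T)\rfloor,\qquad m=kT,\qquad\text{so that}\quad 3m\le n\le6m.
\]
Divide $[m,2m]$ into $k$ intervals of length $T$, called \emph{blocks}. The \emph{label} of a block $[a,b]$ is $g_a^{-1}g_b\in S_T$. The block is \emph{$\varepsilon$-poor} if $\ell(g_a^{-1}g_b)\le\varepsilon T$. We call $g$ \emph{$\rho$-returning} if
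\[
d_S(g_t,g_{t'})\le\rho\quad\text{for some }t\in[m,2m]\text{ and }t'\in[-n,0]\cup[n,2n].
\]

\begin{defn}\label{def:gate}
An element $x\in G$ is a \emph{gate} for $g$ if $x$ and $gx$ are apart, and some function of the form $\phi=\pm p_x+\mathrm{const}$ satisfies
\[
\phi(g^{-1}o),\ \phi(o)<-5\theta,\qquad\phi(go),\ \phi(g^2o)>5\theta .
\]
\end{defn}

\begin{prop}\label{prop:gates}
For every $\varepsilon>0$ there are $R,T_0\in\mathbb N$ with the following property. Let $T\ge T_0$, $n\ge3T$ and $g\in S_n$. If $g$ is not $3R$-returning and at most half of its blocks are $\varepsilon$-poor, then $g$ has at least $\varepsilon m/4$ gates.
\end{prop}

\subsection{The branching lemma}
Say that $x\in G$ \emph{branches} over $Z\subseteq X$ if $Z$ contains three points at pairwise $d_x$-distance greater than $16\theta$.

\begin{lem}\label{lem:branch}
At most $|E||Z|$ elements branch over a finite set $Z\subseteq X$.
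\end{lem}

\begin{proof}
The branching elements form a finite set by Lemma~\ref{lem:barrier}(2). Take a maximal family $x_1,\dots,x_l$ of them that are pairwise apart, numbered so that $d(o,x_i\gamma)$ is non-increasing. Every branching element lies in some $x_iE$, so it suffices to show $l\le|Z|$.

Among three points witnessing that $x_i$ branches, at most one is within $d_{x_i}$-distance $8\theta$ of $o$. So there are $y_i,z_i\in Z$ with
\[
d_{x_i}(y_i,z_i)>16\theta,\qquad d_{x_i}(o,y_i)>8\theta,\qquad d_{x_i}(o,z_i)>8\theta .
\]
Let $\Gamma_i$ be the graph with vertex set $Z$ and one edge from $y_j$ to $z_j$ for each $j\le i$. We claim that $\Gamma_i$ is a forest, and that each of its components is a single vertex or lies in $\Omega(x_j)$ for some $j\le i$.

This is clear for $i=0$. If it holds for $i-1$, then every component of $\Gamma_{i-1}$ has $d_{x_i}$-diameter at most $4\theta$, by Lemma~\ref{lem:behrstock}(2). Hence $y_i$ and $z_i$ lie in different components, and both of these components are contained in $\Omega(x_i)$. This proves the claim. The forest $\Gamma_l$ has $l$ edges, so $l\le|Z|$.
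\end{proof}

\subsection{Proof of Proposition~\ref{prop:gates}}
Choose the constants in the following order. Take an integer $L$ with $28|E|/L\le\varepsilon/8$. By Lemma~\ref{lem:barrier}(2), there is $R$ such that $B_R$ contains $E$ and every $x$ with $d_x(o,ho)>\theta$ for some $h\in B_L$. By equivariance,
\begin{equation}\label{eq:local}
|t-t'|\le L\ \text{ and }\ d_x(g_to,g_{t'}o)>\theta\quad\Longrightarrow\quad d_S(x,g_t)\le R\ \text{ and }\ d_S(x,g_{t'})\le R .
\end{equation}
Finally take $T_0\ge L$ with $2|B_{3R}|/T_0\le\varepsilon/8$.

\medskip
\noindent\textbf{Step 1: Sampling.}
The \emph{sample times} are the multiples of $L$ in $[-n,2n]$, the endpoints of the blocks, and $-n,n,2n$. Consecutive sample times differ by at most $L$. For an interval $J$, let $Z(J)$ be the set of points $g_to$ with $t\in J$ a sample time. For every block $I$,
\begin{equation}\label{eq:samples}
|Z(I)|\le\frac TL+3\le\frac{4T}L,\qquad|Z([-n,2n])|\le\frac{3n}L+k+5\le\frac{24m}L .
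\end{equation}

Let $I=[a,b]$ be a block, let $J$ be $I$ or $[-n,2n]$, and let $x$ be a barrier for $(g_ao,g_bo)$ that does not branch over $Z(J)$. Then each point of $Z(J)$ is within $d_x$-distance $16\theta$ of exactly one of $g_ao$ and $g_bo$. This divides the sample times in $J$ into \emph{type $a$} and \emph{type $b$}. A \emph{switch} is a pair of consecutive sample times $t,t'\in J$ of different types. At a switch we have $d_x(g_to,g_{t'}o)>18\theta$, so by \eqref{eq:local} both $g_t$ and $g_{t'}$ are within $R$ of $x$.

\medskip
\noindent\textbf{Step 2: Locating barriers.}
For a block $I=[a,b]$, let $W(I)$ be the set of barriers for $(g_ao,g_bo)$ that do not branch over $Z(I)$ and are at word distance more than $3R$ from $g_a$ and from $g_b$. By Lemma~\ref{lem:branch} and \eqref{eq:samples},
\begin{equation}\label{eq:W}
|W(I)|\ge\ell(g_a^{-1}g_b)-4|E|T/L-2|B_{3R}| .
\end{equation}
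Let $x\in W(I)$. There is a switch in $I$, so $d_S(x,g_t)\le R$ for some $t\in I$. The definition of $W(I)$ forces $a+2R<t<b-2R$. We claim that
\begin{equation}\label{eq:once}
t'\in[-n,2n]\ \text{ and }\ d_S(x,g_{t'})\le R\quad\Longrightarrow\quad a<t'<b .
\end{equation}
Indeed, $d_S(g_t,g_{t'})\le2R$ and $g$ is not $3R$-returning, so $0<t'<n$. The path is geodesic on $[0,n]$, so $|t-t'|\le2R$, which gives \eqref{eq:once}. In particular, the sets $W(I)$ of different blocks are disjoint.

\medskip
\noindent\textbf{Step 3: Finding gates.}
Suppose that $x\in W(I)$ does not branch over $Z([-n,2n])$. By Step 1 and \eqref{eq:once}, all switches lie inside $I$. Hence the times $-n,0$ have type $a$, and the times $n,2n$ have type $b$. Choose $\phi=\pm p_x+\mathrm{const}$ with $\phi(g_bo)=-\phi(g_ao)>25\theta$. Then $\phi<-9\theta$ at $g^{-1}o$ and $o$, while $\phi>9\theta$ at $go$ and $g^2o$. With $t$ as in Step 2, we also have
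\[
d_S(x,gx)\ge d_S(g_t,g_{t+n})-2R>R,
\]
so $x$ and $gx$ are apart. Thus $x$ is a gate.

At least $k/2$ blocks are not $\varepsilon$-poor. Sum \eqref{eq:W} over all blocks, and apply Lemma~\ref{lem:branch} to $Z([-n,2n])$. The number of gates is at least
\[
\frac{\varepsilon m}2-\frac{4|E|m}L-\frac{2|B_{3R}|m}T-\frac{24|E|m}L\ge\frac{\varepsilon m}4 .
\]
This proves the proposition.\qed

\section{Counting elements with few barriers}\label{SecCount}

\begin{prop}\label{prop:series}
There is $c_1>0$ such that, for every $r\ge0$,
\[
\sum_{h\in G,\ \ell(h)\le r}e^{-\omega\|h\|}\le c_1(r+1).
\]
\end{prop}

We first derive its two consequences.

\begin{proof}[Proof of Theorem~\ref{ThmGrowth} assuming Proposition~\ref{prop:series}]
Put $a_i=|S_i|e^{-\omega i}$. The orbit map is Lipschitz, so Lemma~\ref{lem:barrier}(2) bounds $\ell(h)$ by a constant times $\|h\|+1$. The proposition therefore gives $c_2$ with
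\[
a_0+a_1+\dots+a_n\le c_2(n+1)\qquad\text{for all }n\ge0 .
\]
Since $|S_n|\le|S_i||S_{n-i}|$, we have $\sqrt{a_n}\le\sqrt{a_ia_{n-i}}\le(a_i+a_{n-i})/2$. Averaging over $0\le i\le n$ yields $\sqrt{a_n}\le c_2$, that is, $|S_n|\le c_2^2e^{\omega n}$. As $\omega>0$, summing over spheres gives $|B_n|\le Me^{\omega n}$. The lower bound is Fekete's lemma.
\end{proof}

\begin{cor}\label{cor:poor}
Let $\varepsilon=1/(32Mc_1)$. There are infinitely many $T$ such that
\begin{equation}\label{eq:poor}
|\{h\in S_T:\ell(h)\le\varepsilon T\}|\le\frac{e^{\omega T}}{16M}.
\end{equation}
\end{cor}

\begin{proof}
Take $r=\varepsilon n$ in Proposition~\ref{prop:series}. Each $T\le n$ violating \eqref{eq:poor} contributes more than $1/(16M)$ to the sum. So there are at most $16Mc_1(\varepsilon n+1)=n/2+16Mc_1$ such $T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:series}]
Write $G_r=\{h\in G:\ell(h)\le r\}$ and $H^\pm=\{h\in G:p(ho)=\pm D\}$. With $H$ and $\beta$ from Lemma~\ref{lem:cover}, we have $f^{\pm(D+\beta)}H\subseteq H^\pm$. So there is a finite set $F$ with
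\[
G=FH^+=FH^- .
\]
For each $h\in G$, choose $\hat h\in hF$ with $\hat h^{-1}\in H^-$, and define
\[
\Phi:G_r\times H^+\to G,\qquad\Phi(h,w)=\hat hw .
\]

We bound the fiber of $\Phi$ over an element $g$ of its image. Let $Q$ be the set of all $\hat h$ with $(h,w)\in\Phi^{-1}(g)$. An element of $Q$ determines $w$ and leaves at most $|F|$ choices for $h$, so $|\Phi^{-1}(g)|\le|F||Q|$. Every $x\in Q$ has $p_x(o)=-D$ and $p_x(go)=D$, so
\[
d_x(o,go)=60\theta .
\]
In particular, $Q$ is finite. Choose $x'\in Q$ with $d(o,x'\gamma)$ maximal, and $h'\in G_r$ with $x'\in h'F$.

All but $|E|$ elements $x\in G$ are apart from $x'$. Since $d(h'o,x'o)\le\max_{a\in F}d(o,ao)$, Lemma~\ref{lem:barrier}(2) shows that all but boundedly many $x$ satisfy $d_x(x'o,h'o)\le\theta$. Suppose that $x\in Q$ has both properties. As $go\in\Omega(x')$, Lemma~\ref{lem:behrstock}(2) gives $d_x(go,x'o)\le2\theta$. Hence $d_x(o,h'o)\ge57\theta$, and $x$ is one of the at most $r$ barriers for $(o,h'o)$. Thus $|Q|\le r+c_3$, with $c_3$ independent of $r$ and $g$.

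For $s>\omega$ and $Y\subseteq G$, put $P_s(Y)=\sum_{h\in Y}e^{-s\|h\|}$, which is finite. Let $\kappa=\max_{a\in F}\|a\|$. We have $\|\Phi(h,w)\|\le\|h\|+\kappa+\|w\|$. The fiber bound and the equality $G=FH^+$ give, in turn,
\[
e^{-s\kappa}P_s(G_r)P_s(H^+)\le|F|(r+c_3)P_s(G)\le|F|^2(r+c_3)e^{s\kappa}P_s(H^+).
\]
Cancel the positive factor $P_s(H^+)$ and let $s$ decrease to $\omega$.
\end{proof}

\section{Genericity of WPD elements}\label{SecGeneric}

\subsection{Elements with a gate}
The following ping-pong criterion takes the place of the usual argument with periodic admissible paths \cite{YangSCC}.

\begin{lem}\label{lem:criterion}
An element $g$ that has a gate is strongly contracting and WPD on $X$.
\end{lem}

\begin{proof}
Let $x$ and $\phi$ be as in Definition~\ref{def:gate}. Put $\phi_i(y)=\phi(g^{-i}y)$, so that $|\phi_i(y)-\phi_i(z)|=d_{g^ix}(y,z)$.

\medskip
\noindent\textbf{Step 1: A height function.}
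We apply Lemma~\ref{lem:behrstock}(1) three times to the pair $x,gx$. Since $d_{gx}(go,g^2o)>10\theta$, one of $go,g^2o$ is at $d_{gx}$-distance more than $2\theta$ from $xo$. That point is within $d_x$-distance $2\theta$ of $gxo$, so $\phi_0(gxo)>3\theta$. It follows that $d_x(o,gxo)>2\theta$, so $d_{gx}(o,xo)\le2\theta$. As $\phi_1(o)<-5\theta$, we get $\phi_1(xo)<-3\theta$. Now apply the lemma to the point $g^{-i}y$. For all $y\in X$ and $i\in\mathbb Z$, we obtain
\begin{equation}\label{eq:nested}
\phi_i(y)>\theta\quad\text{or}\quad\phi_{i+1}(y)<-\theta .
\end{equation}
Define $\nu(y)=\sup\{i:\phi_i(y)>0\}\in\mathbb Z\cup\{\pm\infty\}$. By \eqref{eq:nested}, $\phi_i(y)>\theta$ for all $i<\nu(y)$. Hence $\nu(o)=-1$, $\nu(gy)=\nu(y)+1$, and
\begin{equation}\label{eq:cross}
\nu(y)<i<\nu(z)\quad\Longrightarrow\quad d_{g^ix}(y,z)>\theta .
\end{equation}
If $d(y,z)\le1$, then \eqref{eq:cross} and Lemma~\ref{lem:barrier}(1) show that no integer lies strictly between $\nu(y)$ and $\nu(z)$. Since $X$ is geodesic, $\nu$ is finite everywhere, and
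\begin{equation}\label{eq:lip}
|\nu(y)-\nu(z)|\le d(y,z)+1\qquad\text{for all }y,z\in X .
\end{equation}
In particular, $i\mapsto g^io$ is a quasi-isometric embedding.

\medskip
\noindent\textbf{Step 2: Contraction.}
Let $Y=\langle g\rangle o$ and $K=C+\max_{w\in x\gamma}d(o,w)$. Suppose $d(y,z)\le d(y,Y)$. If integers $i,j$ lie strictly between $\nu(y)$ and $\nu(z)$, then $[y,z]$ passes within $K$ of $g^io$ and of $g^jo$, by \eqref{eq:cross} and Lemma~\ref{lem:barrier}(1). Therefore
\[
d(y,z)\ge d(y,Y)+d(g^io,g^jo)-3K,
\]
and $|i-j|\le3K+1$ by \eqref{eq:lip}. So $d(y,z)\le d(y,Y)$ implies $|\nu(y)-\nu(z)|\le K':=3K+3$.

This implication also applies to any point together with a nearest point to it in $Y$. Hence, when $d(y,z)\le d(y,Y)$, the values of $\nu$ on $\pi_Y(y)\cup\pi_Y(z)$ are within $2K'$ of $\nu(y)$. As $\nu(g^io)=i-1$, this set has diameter at most $4K'd(o,go)$.

\medskip
\noindent\textbf{Step 3: WPD.}
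Given $y\in X$ and an integer $r>0$, put $j=2r+4$ and $i=\nu(y)+r+2$. If $h\in\Stab_r(y,g^jy)$, then $\nu(hy)<i<\nu(hg^jy)$ by \eqref{eq:lip}. By \eqref{eq:cross} and equivariance, $d_{h^{-1}g^ix}(y,g^jy)>\theta$. Lemma~\ref{lem:barrier}(2) leaves finitely many possibilities for $h^{-1}g^ix$, and hence for $h$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmGeneric}}
Take $\varepsilon$ from Corollary~\ref{cor:poor}, then $R$ and $T_0$ from Proposition~\ref{prop:gates}, and then fix $T\ge T_0$ satisfying \eqref{eq:poor}. Let $n\ge3T$, with $k$ and $m$ as in Section~\ref{SecGates}. By Proposition~\ref{prop:gates} and Lemma~\ref{lem:criterion}, an element $g\in S_n$ is strongly contracting and WPD unless one of the following two cases occurs. We count each case using Theorem~\ref{ThmGrowth}.

\medskip
\noindent\textbf{Case 1.} \emph{More than half of the blocks are $\varepsilon$-poor.}
The element $g$ is determined by $g_m\in S_m$, the $k$ labels, and $g_{2m}^{-1}g\in S_{n-2m}$. There are at most $2^k$ choices for the set of poor blocks. A poor block has at most $e^{\omega T}/(16M)$ possible labels, and any other block has at most $Me^{\omega T}$. So the number of such $g$ is at most
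\[
M^2e^{\omega(n-m)}\cdot2^k(16M)^{-k/2}M^{k/2}e^{\omega m}=M^2\,2^{-k}e^{\omega n}.
\]

\noindent\textbf{Case 2.} \emph{The element $g$ is $3R$-returning.}
Let $t\in[m,2m]$ and $t'$ be as in the definition, and write $t'=s\pm n$ with $s\in[0,n]$.
\begin{itemize}
\item If $t'=s+n$, then $g\in g_tB_{3R}\,g_s^{-1}$. The vertices $g_t$ and $g_{t'}$ are at distances $n-t$ and $s$ from $g$.
\item If $t'=s-n$, then $g\in g_sB_{3R}\,g_t^{-1}$. The vertices $g_t$ and $g_{t'}$ are at distances $t$ and $n-s$ from $1$.
\end{itemize}
Either way $s\le n-t+3R$, and so $\max\{s,t\}\le n-m+3R$. For fixed $s$ and $t$, the pair $(g_s,g_t)$ is determined by an element of $S_{\min\{s,t\}}$ and an element of $S_{|s-t|}$. It therefore takes at most $M^2e^{\omega\max\{s,t\}}$ values. So the number of such $g$ is at most
\[
2(n+1)^2|B_{3R}|\,M^2e^{\omega(n-m+3R)}.
\]

Since $m\ge n/6$, $k\ge n/(6T)$ and $\omega>0$, both bounds are $O(e^{\omega'n})$ for some $0<\omega'<\omega$. Summing over spheres, only $O(e^{\omega'n})$ elements of $B_n$ fail to be strongly contracting WPD elements. As $|B_n|\ge e^{\omega n}$, the theorem holds with $\lambda=e^{\omega'-\omega}$.\qed

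\begin{rem}[Linear translation length]\label{rem:translation}
Outside the two cases, $g$ has at least $\varepsilon n/24$ gates. This bounds $\tau_X(g)=\lim_{j\to\infty}d(o,g^jo)/j$ from below, as follows.

Let $x$ be a gate, $i\ge2$ and $y\in\{o,go\}$. Then $\phi_{i-1}(y)\le0$, so the derivation of \eqref{eq:nested} gives $d_{g^ix}(y,g^{i-1}xo)\le2\theta$. Hence $d_{g^ix}(o,go)\le4\theta$, and $g^ix$ is not a gate. So each coset $\langle g\rangle x$ contains at most two gates. By \eqref{eq:cross}, every gate $x$ satisfies $d_{g^ix}(o,g^jo)>\theta$ for $0\le i\le j-2$. Lemma~\ref{lem:barrier}(2) now gives $(j-1)\varepsilon n/48\le c_0(d(o,g^jo)+1)$, and therefore
\[
d(o,go)\ge\tau_X(g)\ge\frac{\varepsilon}{48c_0}\,\|g\| .
\]
This also recovers the growth gap for short displacement proved in \cite{DY}.
\end{rem}

\begin{thebibliography}{BBFS19}

\bibitem[Beh06]{Beh}
J.~Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006), 1523--1578.

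\bibitem[BBF15]{BBF}
M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{122} (2015), 1--64.

\bibitem[BBFS19]{BBFS}
M.~Bestvina, K.~Bromberg, K.~Fujiwara and A.~Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. \textbf{65} (2019), 1--32.

\bibitem[BF14]{BFe}
M.~Bestvina and M.~Feighn, \emph{Hyperbolicity of the complex of free factors}, Adv. Math. \textbf{256} (2014), 104--155.

\bibitem[BF02]{BF}
M.~Bestvina and K.~Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. \textbf{6} (2002), 69--89.

\bibitem[Cho24a]{ChoiExp}
I.~Choi, \emph{Pseudo-Anosovs are exponentially generic in mapping class groups}, Geom. Topol. \textbf{28} (2024), 1923--1955.

\bibitem[Cho24b]{ChoiPA}
I.~Choi, \emph{Counting pseudo-Anosovs as weakly contracting isometries}, arXiv:2408.00603.

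\bibitem[Cho25]{ChoiAH}
I.~Choi, \emph{Acylindrically hyperbolic groups and counting problems}, arXiv:2504.20985.

\bibitem[Cou24]{Coulon}
R.~Coulon, \emph{Patterson--Sullivan theory for groups with a strongly contracting element}, Ergodic Theory Dynam. Systems \textbf{44} (2024).

\bibitem[DY26a]{DYtrack}
L.~Ding and W.~Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.

\bibitem[DY26b]{DY}
L.~Ding and W.~Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.

\bibitem[Fuj25]{Fuj}
K.~Fujiwara, \emph{The rates of growth in an acylindrically hyperbolic group}, Groups Geom. Dyn. \textbf{19} (2025), 109--167.

\bibitem[FS23]{FS}
K.~Fujiwara and Z.~Sela, \emph{The rates of growth in a hyperbolic group}, Invent. Math. \textbf{233} (2023), 1427--1470.

\bibitem[GTT18]{GTT}
I.~Gekhtman, S.~J.~Taylor and G.~Tiozzo, \emph{Counting loxodromics for hyperbolic actions}, J. Topol. \textbf{11} (2018), 379--419.

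\bibitem[MM99]{MM}
H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999), 103--149.

\bibitem[McM56]{McM}
B.~McMillan, \emph{Two inequalities implied by unique decipherability}, IRE Trans. Inform. Theory \textbf{2} (1956), 115--116.

\bibitem[Osi16]{Osin}
D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016), 851--888.

\bibitem[PSZ24]{PSZ}
H.~Petyt, D.~Spriano and A.~Zalloum, \emph{Hyperbolic models for CAT(0) spaces}, Adv. Math. \textbf{450} (2024).

\bibitem[Sis16]{Sisto}
A.~Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. \textbf{283} (2016), 649--658.

\bibitem[Yan19]{YangSCC}
W.~Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), no.~23, 7259--7323.

\bibitem[Yan20]{YangGen}
W.~Yang, \emph{Genericity of contracting elements in groups}, Math. Ann. \textbf{376} (2020), 823--861.

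\end{thebibliography}
\end{document}
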